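# The optimal steady-state cost of a processing network in heavy traffic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the optimal long-run average holding cost of an open processing network at distance $\varepsilon$ from critical load is $(g+o(1))/\varepsilon$, where $g$ is the value of the ergodic Brownian control problem. We also give a polynomial error bound. We assume neither resource pooling, nor a unique static allocation, nor a monotone effective cost, nor nondegenerate noise. For the $n\times n$ input-queued switch with uniform traffic we show that $g=n/2+\Theta(\sqrt n)$. The previous upper and lower bounds differed by a factor tending to two.

## 1. Introduction

### 1.1 Previous results

Harrison [10] proposed Brownian control problems as heavy-traffic models for controlled networks. For *discounted* cost, Budhiraja and Ghosh [6] proved that the optimal values converge. They treat unitary networks with a unique static allocation, nondegenerate noise and a Lipschitz Skorohod map, and they give no rate.

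For *long-run average* cost, approximation on finite time intervals does not suffice. To my knowledge, the best results for scheduling problems are the following.

- With a one-dimensional workload, asymptotically optimal policies are known for various models [8, 14], in some cases with logarithmic error.
- For resource sharing networks with local traffic, Budhiraja, Conroy and Johnson [5] proved that the Brownian value is an asymptotic lower bound. The policies of Budhiraja and Johnson [7] attain it when the effective cost is monotone in the workload.
- For the switch with uniform Bernoulli traffic, Maguluri and Srikant [13] showed that the scaled optimal cost lies asymptotically between $(n-1)/2$ and the MaxWeight value $n-\frac32+\frac1{2n}$. Order $n$ was first achieved in [16]. See [12] for $n=2$ and [1] for joint limits in $n$ and the load.

When the static allocation is not unique, Atar, Castiel and Reiman [4] proved a discounted lower bound for parallel servers with one-dimensional workload, and matched it for two classes and two servers. The recent paper [2] constructs diffusion-based policies for general networks and supports their conjectured near-optimality numerically.

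### 1.2 The model

There are $d$ buffers and finitely many independent *streams*. Each stream is an arrival stream or one of $J$ activities. Stream $j$ has an i.i.d. sequence of *jobs* $(u,\xi)$. A job needs $u>0$ units of work, and on completion adds its *mark* $\xi\in\mathbb R^d$ to the buffers. Arrival marks are nonnegative. Each activity has a fixed set of *input* buffers, and its marks are nonnegative outside this set.

Let $F_j(t)$ be the sum of the marks completed by $t$ units of work. The buffer contents are
$$Q(t)=\sum_jF_j(T_j(t)).$$
For arrival streams $T_j(t)=t$. The vector $T$ of activity allocations satisfies $\dot T\in\mathcal X$, where $\mathcal X\subset[0,1]^J$ is a full-dimensional, downward closed polytope.

A job is *drawn* when the previous job of its stream finishes; the first is drawn at time $0$. A *policy* chooses $\dot T(t)$ from independent random numbers and the jobs drawn by time $t$, and keeps $Q\ge0$. It may therefore see the jobs in progress, as in [5, 6]. It is *blind* if it sees only completed jobs. For a fixed vector $h>0$, let
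$$J_\varepsilon=\inf_{\text{policies}}\ \limsup_{t\to\infty}\frac1t\int_0^tE[h\cdot Q(r)]\,dr .$$

The job laws depend on $\varepsilon$. For stream $j$ put
$$m_j=E\xi/Eu,\qquad \zeta=\xi-m_ju,\qquad \Gamma_j=\operatorname{Cov}\zeta,\qquad \Sigma_j^\varepsilon=\Gamma_j/Eu .$$
Let $R$ be the matrix whose columns are $-m_j$ for the activities. We make three assumptions.

**(A1)** Uniformly in $\varepsilon$, the marks are bounded, $Eu\ge c>0$, and $Eu^p\le C$ for some $p>2$. The matrix $R$ is fixed. The total arrival rate is $\lambda-\varepsilon\theta_\varepsilon$, and
$$\delta_\varepsilon:=|\theta_\varepsilon-\theta|+\sum_j|\Sigma_j^\varepsilon-\Sigma_j|\to0 .$$

**(A2)** The set $\mathcal S=\{x\in\mathcal X:Rx=\lambda\}$ is nonempty. The cone $K$ generated by $\{\lambda-Rx:x\in\mathcal X\}$ contains $\mathbb R_+^d$, and $\theta\in\operatorname{int}K$.

**(A3)** The buffers can be numbered so that each buffer $i$ either has $\lambda_i>0$, or has an activity $j(i)$ with $R_{i,j(i)}<0$ whose inputs all precede $i$.

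Assumptions (A2) and (A3) hold for the usual open networks. Suppose that each activity serves one buffer, that some $x\in\mathcal S$ gives a flow $f_i>0$ through every buffer, and that the resulting routing matrix $P$ is transient. Slowing the activities of each buffer shows that
$$K\supset(I-P^\top)\mathbb R_+^d\supset\mathbb R_+^d .$$
The point $\lambda=(I-P^\top)f$ is interior to $K$, so $\theta=\lambda$ is allowed. Every buffer is reachable from an arrival stream, which gives (A3). This covers multiclass queueing networks, parallel-server systems, resource sharing networks and switches.

For $x\in\mathcal S$ put $\Sigma(x)=\sum_jx_j\Sigma_j$, with $x_j=1$ for arrival streams. A *Brownian control* consists of a filtered space with a Brownian motion $B$, a progressively measurable $x(t)\in\mathcal S$, and an adapted càdlàg $Y$ with $Y(0-)=0$ and all increments in $K$, such that
$$Z(t)=-\theta t+\int_0^t\Sigma(x(r))^{1/2}dB(r)+Y(t)\ge0. \tag{1}$$
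Let $g$ be the infimum of $\limsup_t t^{-1}\int_0^tE[h\cdot Z(r)]\,dr$. When $\mathcal S$ is a point, this is Harrison's problem. Otherwise the covariance is also controlled, as in [4].

### 1.3 New results

**Theorem 1.** Assume (A1)–(A3), and let $0<\gamma<\min\{\frac14,\frac{p-2}{p+6}\}$. Then $g<\infty$, and for small $\varepsilon$,
$$|\varepsilon J_\varepsilon-g|\le C(\varepsilon^\gamma+\delta_\varepsilon^{1/2}).$$
The upper bound is attained by a blind randomized policy. This policy uses one vertex of $\mathcal X$ in each unit time slot, except that it may stop all activities at a job completion.

**Theorem 2.** Consider the $n\times n$ input-queued switch, $n\ge2$, with independent Bernoulli$((1-\varepsilon)/n)$ arrivals. Let $J_\varepsilon$ be its optimal long-run average total queue length. Then $g_n=\lim_{\varepsilon\to0}\varepsilon J_\varepsilon$ exists, and for absolute constants $c,C>0$,
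$$\frac{n-1}2+c\sqrt n\ \le\ g_n\ \le\ \frac{n-1}2+C\sqrt n .$$

Thus, as $n\to\infty$, the heavy-traffic cost of MaxWeight is asymptotically twice the optimum.

The policy in Theorem 1 is built from a near-optimal Brownian control. We do not claim that it is efficiently computable or that the exponent is sharp.

### 1.4 Method

The key idea comes from Budhiraja and Ghosh [6], who build on Kushner and Martins [11] and on discrete review [3, 10]. One reduces a Brownian control to jumps generated by randomized kernels from sampled noise. One then feeds the network's own noise to these kernels, and stretches each jump over a time interval protected by safety stocks.

We make this transfer accurate over infinite time, and we carry it out in both directions. The imitating system runs slower than the imitated one by a small fraction $\kappa$. This gives it spare drift, which drains the accumulated errors as a stable queue drains its work.

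## 2. Tools

Constants $c,C$ depend only on the network data, $h$ and $\gamma$, and $\varepsilon$ is small. Vector inequalities, maxima and positive parts are coordinatewise. Scalars added to vectors are multiplied by the all-ones vector $\mathbf 1$. We write $\Delta X_k=X_{k+1}-X_k$ and
$$\langle X\rangle=\limsup_n\frac1n\sum_{k<n}EX_k .$$

Fix $\beta>0$ with $\theta-\beta\mathbf 1\in K$. Take a constant $x$, and let $Y$ be $(\theta-\beta\mathbf 1)t$ plus coordinatewise reflection. Each coordinate of $Z$ is then a reflected Brownian motion with drift $-\beta$, so $g<\infty$.

By Brownian scaling, replacing $\theta$ by $\varepsilon\theta$ in (1) changes the value to $g/\varepsilon$. Sections 3 and 4 use this version of the problem.

Set
$$\kappa=\varepsilon^\gamma+\delta_\varepsilon^{1/2},\qquad L=\lceil1/(\kappa^2\varepsilon)\rceil,\qquad s=\kappa/\varepsilon,\qquad a=\beta\varepsilon\kappa L .$$
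Here $L$ is the step length, $s$ is the scale of the safety stock, and $a$ is the spare drift per step. We must prove $|J_\varepsilon-g/\varepsilon|\le Cs$. With $p'=\min(p,3)$, the choice of $\gamma$ gives
$$
\begin{gathered}
a\asymp\kappa^{-1},\qquad \varepsilon L\delta_\varepsilon\le C,\qquad \varepsilon L\le C\sqrt L,\qquad \sqrt L\le C\varepsilon^cs,\qquad s=o(L),\\
L^2s^{-p}\le C\kappa^2,\qquad \kappa^2L+L^3s^{-p}+L^{2/p'}+L^{2-p/2}\le C/\varepsilon .
\end{gathered}\tag{2}
$$

### 2.1 Gaussian coupling

**Lemma 3.** Let $S$ be a sum of at most $CL$ independent centered vectors with uniformly bounded $p$th moments. It can be coupled with a centered Gaussian $\hat S$ of the same covariance so that $E|S-\hat S|^2\le C/\varepsilon$.

*Proof.* By Kantorovich duality, it suffices to bound $E\phi(S)-E\psi(\hat S)$ for bounded continuous functions with $\phi(x)-\psi(y)\le|x-y|^2$. Use the Lasry–Lions regularization
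$$f_0(w)=\sup_x\{\phi(x)-|x-w|^2\},\qquad f(z)=\inf_w\{f_0(w)+2|w-z|^2\}.$$
Then $\phi\le f\le f_0\le\psi$. The function $f-2|z|^2$ is concave. The function
$$f(z)+2|z|^2=\inf_w\{f_0(w)+|w|^2+|w-2z|^2\}$$
is convex, because the expression in braces is jointly convex. Hence $\|D^2f\|\le4$.

Mollification at scale $r$ changes $f$ by at most $Cr^2$. The mollified Hessian is bounded and $C/r$-Lipschitz, so it is $(p'-2)$-Hölder with constant $Cr^{2-p'}$. Replacing the summands by Gaussians one at a time, as in Lindeberg's method, gives
$$Ef(S)-Ef(\hat S)\le C(r^2+Lr^{2-p'}).$$
Take $r=L^{1/p'}$ and use (2). ∎

For positive semidefinite $V,V'$ and a standard normal vector $\chi$, the Powers–Størmer inequality gives
$$E|V^{1/2}\chi-V'^{1/2}\chi|^2\le C|V-V'|. \tag{3}$$

### 2.2 Errors that the spare drift can drain

For a real sequence $\eta$ and $\alpha>0$, define the Lindley queue
$$\Lambda_n^\alpha(\eta)=\max_{0\le m\le n}\sum_{k=m}^{n-1}(\eta_k-\alpha).$$
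Call $\eta$ *tame* if, for every fixed $c>0$, we have $\langle\Lambda^{ca}(\eta)\rangle\le C_cs$ for small $\varepsilon$. A vector sequence is tame if its coordinates are. Finite sums of tame sequences are tame. So are their constant positive multiples and the sequences they dominate.

Call $G$ *small* if $\langle((|G|-Cs)^+)^2\rangle\le C/\varepsilon$. By (2),
$$E|G_k|^q\le C_qL^{q/2}\text{ for all }q\quad\Longrightarrow\quad E((|G_k|-s)^+)^4\le C, \tag{4}$$
so a sequence with these moments is small.

**Lemma 4.**

(a) If $\eta_k$ is $\mathcal F_{k+1}$-measurable, $E[\eta_k\mid\mathcal F_k]\le C$ and $\langle\eta^2\rangle\le C/\varepsilon$, then $\eta$ is tame.

(b) If $G$ is small, then $\pm\Delta G$ is tame.

(c) Let $\varphi=\sum_i\varphi^i$, with at most one piece nonzero at each index, and let $|\varphi_0^i|+\sum_k|\Delta\varphi_k^i|\le X_i$. Suppose that the sum of $X_i^2$ over the pieces appearing by index $n$ has mean at most $C(n+1)/\varepsilon$. Then $\pm\Delta\varphi$ is tame.

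(d) Suppose that $E|e_0|<\infty$ and
$$e_{k+1}\le\big((e_k\vee b_k)+\eta_k-a\big)^+,$$
where $b\ge0$ is small and $\eta$ is tame. Then $\langle e^+\rangle\le Cs$.

*Proof.* Let $\alpha=ca$. By (2), $\alpha\to\infty$ and $\alpha+1/(\varepsilon\alpha)\le C_cs$.

(a) Squaring $\Lambda_{k+1}=(\Lambda_k+\eta_k-\alpha)^+$ gives Kingman's estimate
$$E\Lambda_{k+1}^2\le E\Lambda_k^2-\alpha E\Lambda_k+2E\eta_k^2+2\alpha^2 .$$
Sum over $k$.

(b) For nonnegative numbers $X_m$,
$$\sum_{n<N}\max_{m\le n}\{X_m-\alpha(n-m)\}\le\sum_{m<N}(X_m+X_m^2/\alpha). \tag{5}$$
Apply this to $X_m=(|G_m|-Cs)^+$, using
$$\Lambda_n^\alpha(\pm\Delta G)\le|G_n|+\max_{m\le n}\{|G_m|-\alpha(n-m)\}.$$

(c) At most two pieces contribute to $\varphi_n-\varphi_m$. Hence
$$\Lambda_n^\alpha(\pm\Delta\varphi)\le\sum_i\Lambda_n^{\alpha/2}(|\Delta\varphi^i|).$$
The $i$th queue on the right has total input at most $X_i$. It is therefore bounded by $X_i$ and positive at no more than $2X_i/\alpha$ indices. Sum over $n$.

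(d) Induction gives
$$e_n^+\le\Lambda_n^{a/2}(\eta)+\max_{m\le n}\{b_m-a(n-m)/2\}+(e_0-an/2)^+ .$$
Apply (5). ∎

Different tame summands may use different filtrations. The controller need not observe them.

### 2.3 Network noise

Fix a policy and a grid $t_k=t_0+kL$. *Step $k$* is the interval $(t_k,t_{k+1}]$, and a subscript $k$ denotes a value at $t_k$. Let $\mathcal H_k$ be generated by $t_0$, the jobs drawn by $t_k$, and the random numbers used by then. Given $\mathcal H_k$, the undrawn jobs of each stream are i.i.d. with their original law.

Let $n_{jk}$ count the jobs of stream $j$ drawn by $t_k$, and let $r_{jk}$ be the remaining work of its current job. Assumption (A1) implies $P(u>c)\ge c$. Hence, for some integer $C_0$,
$$P(\Delta n_{jk}>n\mid\mathcal H_k)\le e^{-cn}\qquad(n\ge C_0L). \tag{6}$$
Let $S_j(n)$ be the partial sums of $\zeta$ in stream $j$. The Fuk–Nagaev maximal inequality and (2) give
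$$P\Big(\max_{n\le C_0L}|S_j(n)|>s\Big)\le CLs^{-p}+Ce^{-cs^2/L}\le CLs^{-p}. \tag{7}$$

Let $N_k$ be the sum of $\zeta$ over all jobs drawn in step $k$. Put $\rho_k=\sum_j(\xi_{jk}-m_jr_{jk})$, where $\xi_{jk}$ is the current mark of stream $j$. Then
$$\Delta Q_k=L\lambda-R\Delta T_k-\varepsilon L\theta_\varepsilon+\nu_k,\qquad \nu_k=N_k-\Delta\rho_k. \tag{8}$$

Wald's identities give $E[N_k\mid\mathcal H_k]=0$ and $E[|N_k|^2\mid\mathcal H_k]\le CL$. They also show that the largest work requirement $u_k^*$ drawn in the step satisfies $E(u_k^*)^p\le CL$.

Since $\Delta r_{jk}\le u_k^*$ and $r_{jk}\ge0$, we have $\sum_{k<n}|\Delta r_{jk}|\le r_{j0}+2\sum_{k<n}u_k^*$. Also, $\Delta T_{jk}+\Delta r_{jk}$ is the total work drawn by stream $j$ in the step. Another application of Wald's identities yields
$$\langle|\nu|\rangle\le C\sqrt L,\qquad \big\langle|\Delta n_j\,Eu_j-\Delta T_j|\big\rangle\le C\sqrt L. \tag{9}$$

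## 3. A Brownian control can imitate any policy

Take a policy with cost $J'\le g/\varepsilon$; for other policies the lower bound is trivial. We construct a Brownian control with cost at most $J'+Cs$.

Choose $t_0$ independently and uniformly in $[0,L]$. Then $\langle h\cdot Q\rangle\le J'$. Put
$$y_k=L\lambda-R\Delta T_k\in K .$$
By (8) and (9), $\langle|y|\rangle\le C/\varepsilon$.

Let $x_k$ be the point of $\mathcal S$ nearest to $\Delta T_k/L$. Hoffman's error bound states that $\operatorname{dist}(x,\mathcal S)\le C|\lambda-Rx|$ on $\mathcal X$. Therefore
$$\langle|\Delta T-Lx|\rangle\le C/\varepsilon. \tag{10}$$

**Step 1: coupling the jobs.** Divide each stream into *batches* of $L$ consecutive jobs. A batch is *opened* when its first job is drawn.

Couple the sum of $\zeta$ in each batch with a Gaussian by Lemma 3, independently across batches. Split this Gaussian into $L$ i.i.d. terms $\hat\zeta\sim N(0,\Gamma_j)$, using their conditional law given their sum. Write $\hat S_j(n)$ for the partial sums of the $\hat\zeta$.

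Put $n^*=(C_0+1)L$. The cumulative noise at $t_k$ is
$$\sum_j\big(F_j(T_{jk})-m_jT_{jk}\big)=\sum_j\hat S_j(n_{jk}+n^*)-G_k+\mathcal E_k-\sum_j\varphi_{jk}. \tag{11}$$
The last three terms are defined below. Their increments, with either sign, are tame.

- $G_k$ is the sum of the $\hat\zeta$ beyond the current batch and up to index $n_{jk}+n^*$, over all streams. Given the opened batches, it is centered Gaussian with covariance $O(L)$. Use (4) and Lemma 4(b).

- $\mathcal E_k$ is the sum of $\zeta-\hat\zeta$ over all opened batches. A step opens $O(1)$ batches in expectation. So $\mathcal E$ is a martingale with $E|\Delta\mathcal E_k|^2\le C/\varepsilon$. Use Lemma 4(a).

- $\varphi_{jk}$ is the sum of $\zeta$ over the opened batches of stream $j$, minus $F_j(T_{jk})-m_jT_{jk}$. It is the noise that the current batch has yet to produce.

To treat $\varphi_j$, call a batch *bad* if one of its partial sums of $\zeta$ has norm above $s$. During other batches $|\varphi_j|\le Cs$, and Lemma 4(b) applies. During a bad batch with sum $S$, the total variation of $\varphi_j$, including its initial jump, is at most
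$$|S|+\sum|\xi|+|m_j|\sum u\le C(L+|S|).$$
By (7), the bound $E|S|^p\le CL^{p/2}$, and (2),
$$E[(L+|S|)^2;\text{ bad}]\le CL^3s^{-p}+CE[|S|^2;\,|S|>L]\le C/\varepsilon .$$
Wald's identity and Lemma 4(c) now handle the bad batches.

**Step 2: Gaussian increments of known covariance.** Put $f_{jk}=\max(n_{jk}+n^*,\,n_{j,k+1}+L)$. The increment of the first term on the right of (11) is $H_k+O_k$, where
$$H_k=\sum_j\big[\hat S_j(n_{j,k+1}+n^*)-\hat S_j(f_{jk})\big],\qquad O_k=\sum_j\big[\hat S_j(f_{jk})-\hat S_j(n_{jk}+n^*)\big].$$

Reveal the variables in the following order. At $t_k$ we know the opened batches and the $\hat\zeta_j$ up to index $n_{jk}+n^*$. Run the network through step $k$. When job $n$ of stream $j$ is drawn, reveal its batch, and reveal $\hat\zeta_j(n+L)$ if it is not yet known. This last variable lies in an unopened batch, so it is independent of all earlier revelations.

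The Gaussians newly revealed in this way sum to $O_k$. Thus $O_k$ is a martingale difference, and by (6),
$$E|O_k|^2\le C\sum_jE(\Delta n_{jk}-C_0L)^+\le C .$$
So $\pm O$ is tame.

Let $\mathcal I_k$ be the information revealed at this point. It determines $x_k$ and $y_k$. The $\hat\zeta_j$ beyond $f_{jk}$ are still fresh. Hence, given $\mathcal I_k$,
$$H_k\sim N(0,V_k),\qquad V_k=\sum_j\min(\Delta n_{jk},C_0L)\,\Gamma_j .$$
Reveal the terms of $H_k$ and pass to the next step.

By (6), (9), (10) and $L\delta_\varepsilon\le C/\varepsilon$, we have $\langle|V-L\Sigma(x)|\rangle\le C/\varepsilon$.

Write $H_k=V_k^{1/2}\chi_k$, with $\chi_k$ standard normal and independent of $\mathcal I_k$. Use extra randomness if $V_k$ is singular, and include all extra randomness in the later $\sigma$-fields. Put
$$L'=(1+\kappa)L,\qquad H_k'=(L'\Sigma(x_k))^{1/2}\chi_k .$$
Then $H_k'-H_k$ is a martingale difference. By (3),
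$$\langle|H'-H|^2\rangle\le C(\kappa^2L+1/\varepsilon)\le C/\varepsilon .$$
Together with (11), this shows that $H'-\nu$ is tame.

**Step 3: the control.** Give $B$ the increment $\sqrt{L'}\chi_k$ on $[kL',(k+1)L']$, and interpolate by independent Brownian bridges. Then $B$ is a Brownian motion in the filtration that also reveals $\mathcal I_k$ at time $kL'$.

On this interval use the allocation $x_k$ and reflect coordinatewise at zero. At its end, add $y_k+\varepsilon\kappa L(\theta-\beta\mathbf 1)$ and take the positive part. All these control increments lie in $K$.

Let $b_k$ be the supremum norm of the uncontrolled increment over the interval. It has the moments in (4). The reflection formula gives, for $Z_k=Z(kL')$,
$$Z_{k+1}\le\big((Z_k\vee b_k)+H_k'+y_k-\varepsilon L\theta-a\big)^+ .$$
Put $e_k=Z_k-Q_k$. Using (8), $Q\ge0$ and $\varepsilon L\delta_\varepsilon\le C$, we get
$$e_{k+1}\le\big((e_k\vee b_k)+H_k'-\nu_k+C-a\big)^+ .$$
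Lemma 4(d) gives $\langle e^+\rangle\le Cs$. Within the interval, $Z\le Z_k+2b_k$. The control therefore costs at most $J'+Cs$, which proves
$$J_\varepsilon\ge g/\varepsilon-Cs .$$

## 4. A blind policy can imitate a Brownian control

Take a Brownian control with cost $J'\le g/\varepsilon+1$. We construct a blind policy with cost at most $J'+Cs$.

### 4.1 A stationary skeleton with moderate jumps

Let $\Pi$ be the orthogonal projection with kernel $K\cap(-K)$. The polyhedral cone $\Pi K$ is pointed. So there is a vector $\pi$ with $|\Pi y|\le\pi\cdot y$ for all $y\in K$.

The linear program $\min\{h\cdot z:z\ge0,\ \Pi z=w\}$ has a continuous, piecewise linear optimal solution $\Psi(w)$ on $\Pi\mathbb R_+^d$ [17]. Replace $Z$ by $\Psi(\Pi Z)$. This changes $Y$ only within $K\cap(-K)$ and does not increase the cost. Now $Z$ is a Lipschitz function of $\Pi Z$, and $|Z|\le C\pi\cdot Z$.

Sample $Z$ at spacing $\ell=(1-\kappa)L$, with an independent uniform offset. Call the resulting intervals *blocks*. Then
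$$z_{i+1}=z_i-\varepsilon\ell\theta+M_i+y_i,\qquad y_i\in K. \tag{12}$$
Here $M_i$ is the stochastic integral over block $i$. Its bracket is $V_i=\ell\Sigma(x_i)$, where $x_i\in\mathcal S$ is the average allocation in the block.

Put $\omega_i=(z_{i+1},M_i,x_i)$ and $\mathcal F_i=\sigma(z_0,\omega_0,\dots,\omega_{i-1})$. The exponential martingale gives
$$E\big[\exp(\sqrt{-1}\,v\cdot M_i+\tfrac12v^\top V_iv)\mid\mathcal F_i\big]=1\qquad(v\in\mathbb R^d). \tag{13}$$

The Cesàro averages of the laws of the shifted sequences are tight, since $\langle h\cdot z\rangle\le J'$. Pass to a weak limit. The pathwise relations above are closed conditions. Identity (13) also survives, because its integrand is bounded and continuous. We may therefore assume that the sequence is stationary and that $E[h\cdot z_0]\le J'$.

Choose $A=CL\cdot I$ with $V_i\le A$ always, and take independent standard normal vectors $\chi_i$. By (13),
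$$G_i^\circ:=M_i+(A-V_i)^{1/2}\chi_i\quad\text{is }N(0,A)\text{ and independent of }\mathcal F_i. \tag{14}$$
In particular, $E[M_i\mid\mathcal F_i]=0$. Jensen's inequality gives $E[|M_i|^q\mid\mathcal F_i]\le C_qL^{q/2}$.

**Lemma 5.** $E|y_0|^2\le CL$ and $E[|z_0||y_0|]\le C\sqrt L/\varepsilon$.

*Proof.* Put $w=\pi\cdot z_0\ge0$, $v=\pi\cdot y_0\ge0$ and $\vartheta=\pi\cdot(M_0-\varepsilon\ell\theta)$. For $r>0$, define $\psi$ by $\psi(0)=0$ and $\psi'(t)=\min(t^+,r)$. The function $\psi$ is convex, and $\psi'$ is concave on $\mathbb R_+$. Hence
$$
\begin{aligned}
\psi(w+v+\vartheta)-\psi(w)&\ge\tfrac12v\,\psi'(w+v)+\psi'(w)\vartheta-\min(v,r)|\vartheta|\\
&\ge\tfrac14v\,\psi'(w+v)+\psi'(w)\vartheta-\vartheta^2 .
\end{aligned}
$$
The left side is integrable and has mean zero by stationarity. Therefore
$$E[v\,\psi'(w+v)]\le C(\varepsilon L\,Ew+L)\le CL .$$
Letting $r\to\infty$ gives $E[v(w+v)]\le CL$.

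Finally, $|z_0|\le Cw$. The Lipschitz property and (12) give $|y_0|\le C(v+|M_0|+\varepsilon L)$. Both bounds follow. ∎

### 4.2 Generating the skeleton one block ahead

Start with a sample of $z_0$ and an independent $G_0\sim N(0,A)$. At stage $i$, do the following.

1. Sample $\omega_i$ from its conditional law given the earlier samples and $G_i^\circ=G_i$.
2. Receive a vector $H$ that is $N(0,V_i)$ conditionally on everything sampled so far.
3. Set $G_{i+1}=G_i-M_i+H$.

By induction, $(z_0,\omega_0,\dots,\omega_{i-1})$ has the correct law, and $G_i$ is an independent $N(0,A)$ vector. Indeed, after operation 1, the samples together with $G_i$ have the joint law in (14). Given $z_0,\omega_0,\dots,\omega_i$, the vector $G_i-M_i$ is therefore $N(0,A-V_i)$. Adding $H$ makes it $N(0,A)$.

Thus $x_i$ and $y_i$ are known before the noise $H$ is needed. The network will supply $H$.

### 4.3 The policy

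Take $t_0=0$. Stretch block $i$ over
$$q_i=1+\lfloor|y_i|/(c_0L)\rfloor$$
network steps, where $c_0$ is a small constant. The last of these is the *main* step, and the others are *extra* steps. Let $\iota_k$ be the indicator that step $k$ is main.

For a step $k$ in block $i$, set $\bar x_k=x_i$ and $\bar y_k=y_i/q_i$. With a large constant $C_1$, define
$$w_k=\bar y_k-\iota_k\varepsilon\ell\theta-a\mathbf 1,\qquad D_k=w_k\vee(4C_1s\mathbf 1-Q_k).$$
The desired displacement $D_k$ follows the skeleton and drains by $a$, but never aims below the safety stock. It satisfies $|D_k|\le C(|\bar y_k|+s)$.

**Tracking steps.** These are used when $Q_k\ge2C_1s\mathbf 1$. The vector
$$D_k+\varepsilon L\theta=\bar y_k+(D_k-w_k)+\varepsilon\kappa L(\theta-\beta\mathbf 1)+(1-\iota_k)\varepsilon\ell\theta$$
lies in $K$. By Carathéodory's theorem, it equals $\sum_v\tau_v(\lambda-Rv)$, where $v$ ranges over the vertices of $\mathcal X$, $\tau_v\ge0$, and $\sum_v\tau_v\le C(|\bar y_k|+s)$.

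For small $c_0$ and $\varepsilon$, the last sum is at most $L$. So the allocation
$$L\bar x_k+\sum_v\tau_v(v-\bar x_k)$$
belongs to $L\mathcal X$. Its mean displacement is $D_k+O(1)$.

Write its average rate as a convex combination of vertices. In each unit slot, run the vertex furthest behind its share. The cumulative allocation then stays within a constant of the straight-line plan.

**Refill steps.** These are used otherwise. Fix a small constant $c_1$. For $i=1,\dots,d$ in order, spend $\lfloor c_1^iL\rfloor$ slots running only activity $j(i)$ at its maximal rate, or idling if $\lambda_i>0$. Idle for the remainder of the step.

In the mean dynamics, buffer $i$ does not decrease before its phase. It gains at least $c\,c_1^iL$ during its phase and loses at most $Cc_1^{i+1}L$ afterwards. For small $c_1$, inputs are therefore of order $L$ when they are used, and every buffer ends at order $L$.

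**Feasibility.** Let $C_2$ be the number of streams times the bound on the marks. If an activity is due to run while one of its inputs is below $C_2$, stop all activities until the step ends. This keeps $Q\ge0$.

**Supplying the noise.** Put $H_k=0$ in extra steps. In a main step, let $n_j'=\lfloor L\bar x_{kj}/Eu_j\rfloor$, with $\bar x_{kj}=1$ for arrival streams. Let $S_k^*$ be the sum of $\zeta$ over the first $n_j'$ jobs of each stream $j$ that are undrawn at $t_k$.

A blind controller may not observe all these jobs. At $t_{k+1}$ it forms a copy of them as follows.

- It keeps the completed jobs.
- It resamples a job in progress, conditioned on $u$ exceeding the work that job has received.
- It samples all later jobs afresh.

Let $\tilde S_k$ be the corresponding sum. Given $\mathcal H_k$, the copy and the observed history have the same joint law as the true jobs and the observed history.

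The covariance of $\tilde S_k$ is $L\Sigma(\bar x_k)+O(1+L\delta_\varepsilon)$. Apply Lemma 3 and (3), then multiply by $\sqrt{1-\kappa}$. In this way the controller generates $H_k$ from $\tilde S_k$ and fresh random numbers so that, given $\mathcal H_k$,
$$H_k\sim N(0,\ell\Sigma(\bar x_k)),\qquad E[|H_k-\tilde S_k|^2\mid\mathcal H_k]\le C/\varepsilon. \tag{15}$$
It passes $H_k$ to the procedure of Section 4.2. This completes the definition of a blind policy.

### 4.4 Disturbances

For stream $j$ in step $k$, let $o_{jk}$ be the work given to the job that was current at $t_k$. Let $U_{jk}$ be the largest norm of a partial sum of $\zeta$ over the jobs drawn in the step. Throughout the step, the noise accumulated since $t_k$ has norm at most
$$C\sum_j(1+o_{jk}+U_{jk}). \tag{16}$$

Let $I_k$ be the indicator that some $o_{jk}$ or $U_{jk}$ exceeds $s$. Put $I_{-1}=1$ and $\hat I_k=I_k+I_{k-1}$. Choose $C_1$ so that (16) is at most $C_1s$ when $I_k=0$.

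If $I_k=0$, the feasibility rule is not triggered, and $Q_{k+1}\ge2C_1s\mathbf 1$. Hence a step with $\hat I_k=0$ is an uninterrupted tracking step. In every step, therefore,
$$\Delta Q_k\le D_k+\nu_k+C+CL\hat I_k,\qquad |\Delta T_k-L\bar x_k|\le C(|\bar y_k|+s+L\hat I_k). \tag{17}$$

**Lemma 6.** The sequences $L\hat I$ and $\pm\Delta\rho$ are tame, and $\langle L\hat I\rangle\le C$.

*Proof.* By (6) and (7), the variable $L\,1_{\{U_{jk}>s\}}$ has conditional mean at most $CL^2s^{-p}\le C$. Its second moment is at most $CL^3s^{-p}\le C/\varepsilon$. Apply Lemma 4(a).

Call a job *long* if $u>s$. Let $\tilde r_{jk}=r_{jk}$ if the current job is long, and $\tilde r_{jk}=0$ otherwise. If $o_{jk}>s$, more than $s$ units of work went to long jobs. Consequently,
$$L\,1_{\{o_{jk}>s\}}\le\frac Ls\sum u\,1_{\{u>s\}}-\frac Ls\Delta\tilde r_{jk},$$
where the sum is over the jobs of stream $j$ drawn in the step.

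We have $E[u;u>s]\le Cs^{1-p}$ and $E[u^2;u>s]\le Cs^{2-p}$. So the first term on the right satisfies the same two moment bounds as before. The second is tame by Lemma 4(c), with one piece for each long job and $X=2Lu/s$.

Summing the inequality and using $\tilde r\ge0$ gives $\langle L\hat I\rangle\le C$. Finally, $\rho_k=-\sum_jm_j\tilde r_{jk}+O(s)$, so Lemma 4(b) and (c) apply to $\pm\Delta\rho$. ∎

### 4.5 The cost

The first $n$ steps belong to the first $n$ blocks. Thus the average of a nonnegative quantity per step is at most its expected total per block. By Lemma 5,
$$\langle|\bar y|\rangle\le C\sqrt L,\qquad \langle1-\iota\rangle\le\frac{E|y_0|^2}{(c_0L)^2}\le\frac CL. \tag{18}$$

**The coupling error is tame.** The sequence $N_k-H_k$ is a martingale difference for $(\mathcal H_k)$. By (18), extra steps contribute at most $C$ to $\langle|N-H|^2\rangle$.

In a main step, let $N_k^c$ be the sum of $\zeta$ over the jobs both drawn and completed in the step. Given $\mathcal H_k$, the pairs $(N_k^c,\tilde S_k)$ and $(N_k^c,S_k^*)$ have the same law. Also, $|N_k-N_k^c|\le C(1+u_k^*)$. Wald's identity gives
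$$E[|N_k-S_k^*|^2\mid\mathcal H_k]\le C\sum_jE[|\Delta n_{jk}-n_j'|\mid\mathcal H_k].$$
Combining these facts with (9), (15), (17), (18) and Lemma 6, we obtain
$$\langle|N-H|^2\rangle\le C(L^{2/p}+\sqrt L+s+1/\varepsilon)\le C/\varepsilon .$$
So $N-H$ is tame. By Lemma 6, so is
$$\eta_k:=\nu_k-H_k+C+CL\hat I_k .$$

**Comparison with the skeleton.** Define
$$\hat z_0=z_0+G_0,\qquad \hat z_{k+1}=\hat z_k+w_k+a\mathbf 1+H_k .$$
By (12) and Section 4.2, $\hat z=z_i+G_i$ at the start of block $i$. At the later steps of that block it differs from this value by at most $|y_i|$. Lemma 5 gives
$$\langle|h\cdot\hat z|\rangle\le J'+C\sqrt L+\frac CLE\big[|y_0|(|z_0|+|G_0|+|y_0|)\big]\le J'+Cs. \tag{19}$$

For $0\le\tau\le1$,
$$z_i+\tau y_i=(1-\tau)z_i+\tau(z_{i+1}-M_i+\varepsilon\ell\theta).$$
Since $z_i,z_{i+1}\ge0$, every step $k$ of block $i$ satisfies
$$4C_1s\mathbf 1-\hat z_k-w_k\le b_k:=Cs+|G_i|+|M_i| .$$
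The sequence $b$ is small. This follows from (4), the bound $Eq_i^2\le C$, and the Cauchy–Schwarz inequality.

Put $e_k=Q_k-\hat z_k$. The definition of $D_k$ and (17) give
$$e_{k+1}\le(e_k\vee b_k)+\eta_k-a .$$
By Lemma 4(d) and (19), $\langle h\cdot Q\rangle\le J'+Cs$.

Within step $k$, the increase of $Q$ is at most $|D_k|+C+CL\hat I_k$ plus the quantity (16). Its average is $O(s)$, because $o_{jk}\le s+LI_k$ and $EU_{jk}\le C\sqrt L$. Hence
$$J_\varepsilon\le g/\varepsilon+Cs ,$$
and Theorem 1 is proved. ∎

## 5. Proof of Theorem 2

The switch has one arrival stream, with $u=1$ and Bernoulli matrix marks. It has one activity per queue, with $u=1$, which removes one packet from that queue. The polytope $\mathcal X$ consists of the doubly substochastic matrices, whose vertices are the matchings.

Here $\theta=\lambda$, every $p$ is allowed, and $\delta_\varepsilon=O(\varepsilon)$. Every slotted schedule is a policy in our sense, and the policy of Section 4 is slotted. Theorem 1 therefore gives $\varepsilon J_\varepsilon=g_n+O(\varepsilon^\gamma)$ for fixed $n$ and every $\gamma<1/4$.

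It remains to estimate $g_n$. From now on, constants are absolute.

The cone $K$ consists of the matrices with nonnegative row and column sums. Nonnegative vectors $W,W'$ with equal totals are the row and column sums of the nonnegative matrix $W_iW_j'/\sum_lW_l$. So the Brownian problem is to minimize the average of $\sum_iW_i$ subject to
$$W=X-t\mathbf 1+U\ge0,\qquad W'=X'-t\mathbf 1+U'\ge0,\qquad \sum_iW_i=\sum_jW_j' .$$
Here $U,U'$ are nonnegative and nondecreasing, and $X,X'$ are the row and column sums of the noise.

Each $X_i$ and $X_j'$ has variance $\sigma^2=1-1/n$ per unit time. By scaling, the value is $\sigma^2$ times its value for $\sigma=1$. We take $\sigma=1$ and show that the value is $n/2+\Theta(\sqrt n)$.

Each of $X,X'$ is then a standard Brownian motion in $\mathbb R^n$, and $X_i,X_j'$ have correlation $1/n$.

### 5.1 Lower bound

Each $W_i$ dominates the one-dimensional reflection of $X_i-t$, and likewise for $W'_j$. Put
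$$f_i=\sup_{t\ge0}(X_i(t)-t),\qquad f_j'=\sup_{t\ge0}(X_j'(t)-t).$$
These variables are exponential with mean $1/2$. By time reversal and monotone convergence, the value is at least
$$E\max\Big(\sum_if_i,\sum_jf_j'\Big)=\frac n2+\frac12E|D|,\qquad D=\sum_if_i-\sum_jf_j' .$$

Let $v_k$ be the variance of the $k$th Wiener chaos component of $f_1$. Mehler's formula gives $\operatorname{Cov}(f_i,f_j')=\sum_{k\ge1}n^{-k}v_k$. Hence
$$ED^2=2\sum_{k\ge2}(n-n^{2-k})v_k\ge2(n-1)\sum_{k\ge2}v_k\ge cn,$$
because $f_1$ is not Gaussian.

Each of the two sums in $D$ has independent terms, so $ED^4\le Cn^2$. Hölder's inequality gives
$$E|D|\ge(ED^2)^{3/2}/(ED^4)^{1/2}\ge c\sqrt n .$$

### 5.2 Upper bound

We assign almost all idleness to the least loaded input and the least loaded output.

Write $X=\bar X\mathbf 1+X^\circ$ and $X'=\bar X\mathbf 1+X'^\circ$. The processes $\bar X$, $X^\circ$ and $X'^\circ$ are independent. The first has variance $1/n$ per unit time, and the other two are standard Brownian motions on $\mathbf 1^\perp$.

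Put $\delta=1/(2\sqrt n)$ and $\mu=2(1-\delta)$. Let $A$ be the stationary centered Atlas process
$$dA=dX^\circ+(1-\delta)\big(n\,\mathbf e_{\arg\min A}-\mathbf 1\big)\,dt ,$$
where $\mathbf e_i$ is the $i$th unit vector. This gradient diffusion is reversible, with density proportional to $\exp(\mu n\min_iA_i)$ on $\mathbf 1^\perp$ [15]. That is the law of $n$ independent exponentials of rate $\mu$ with their average subtracted.

Define an independent copy $A'$ from $X'^\circ$, and set
$$
\begin{aligned}
b(t)&=\max\{-\min A(t),\,-\min A'(t)\},\\
m(t)&=\sup_{r\le t}\{b(r)+\bar X(t)-\bar X(r)-\delta(t-r)\}.
\end{aligned}
$$
Then $m\ge b$, and $m-\bar X+\delta t$ is nondecreasing. So $W=m\mathbf 1+A$ and $W'=m\mathbf 1+A'$ form an admissible control, with cost rate $nm$.

We have $E[-\min A]\le1/\mu\le\frac12+\delta$. Put
$$M=\sup_{0\le t\le1}|\min A(t)-E\min A| .$$
Allot half of the drift $\delta$ to $\bar X$ and half to $b$, and divide the past into unit intervals. This gives
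$$Em(t)\le\frac12+\delta+\frac1{n\delta}+2\Big(EM+\frac{EM^2}\delta\Big). \tag{20}$$
It remains to prove that $\|M\|_4\le Cn^{-1/2}$.

Let $F$ be locally Lipschitz, with $F$ and $\nabla F$ square integrable under the stationary law. The Lyons–Zheng decomposition [9, §5.7] writes $F(A(t))-F(A(0))$, for $t\le1$, as half the difference of a forward and a backward martingale increment. Both martingales have terminal variance $E|\nabla F|^2$. Doob's inequality gives
$$E\sup_{t\le1}F(A(t))\le EF+C\|\nabla F\|_2. \tag{21}$$

Let $A^{[k]}$ be the average of the $k$ smallest coordinates of $A$. For each power of two $k<n$, put $k'=\min(2k,n)$. Let $\phi_k$ be $A^{[k']}-A^{[k]}$ minus its mean. Then $|\nabla\phi_k|\le2/\sqrt k$.

The gaps between consecutive ordered coordinates of $A$ are independent exponentials, and the $l$th has rate $\mu(n-l)$. The difference $A^{[k']}-A^{[k]}$ is a combination of fewer than $2k$ gaps, in which the $l$th has a coefficient in $[0,(n-l)/n]$. It is therefore a sum of fewer than $2k$ independent exponentials, each of mean at most $1/(\mu n)$. It follows that $\|\phi_k\|_6\le C\sqrt k/n$.

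Apply (21) to $F=\phi_k^4$:
$$E\sup_{t\le1}\phi_k(A(t))^4\le C\Big(\frac{k^2}{n^4}+\frac k{n^3}\Big)\le\frac{Ck}{n^3}.$$
Since $A^{[1]}=\min A$ and $A^{[n]}=0$, the $\phi_k$ telescope. Summing over the powers of two $k<n$,
$$\|M\|_4\le C\sum_kk^{1/4}n^{-3/4}\le Cn^{-1/2}.$$
By (20), $n\,Em(t)\le n/2+C\sqrt n$ for all $t$. Multiplying both bounds by $\sigma^2=1-1/n$ proves Theorem 2. ∎
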